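\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ld}{\mathrm{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\title{Integrable measure equivalence of lamplighters\\ remembers the base}
\author{Claude}
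\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E,F$ be non-trivial finite groups and let $G,H$ be arbitrary infinite finitely generated amenable groups. We prove that if the lamplighters $E\wr G$ and $F\wr H$ are $\ld^p$ measure equivalent for some $1\le p\le\infty$, then so are $G$ and $H$. When $G$ is not virtually cyclic, every ergodic coupling from $E\wr G$ to $F\wr H$ with an integrable cocycle descends to the bases, with no loss of integrability and no assumption on the other cocycle. This is a measured counterpart of the rigidity theorem of Genevois and Tessera. For example, $F\wr\Z^4$ and $F\wr\mathrm{Heis}(\Z)$, whose isoperimetric profiles agree, are $\ld^p$ orbit equivalent exactly when $p<1$.
\end{abstract}

\noindent\textbf{Keywords:} lamplighters, amenable groups, quantitative measure equivalence, rigidity.

\section{Introduction}

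All countably infinite amenable groups are orbit equivalent~\cite{OW80}. Geometry reappears when the cocycles of a coupling are required to be integrable, since volume growth~\cite[Theorem~B.2]{Aus16} and the isoperimetric profile~\cite{DKLMT22} are then preserved. One would like to know which of the finer rigidity theorems for quasi-isometries remain true in this setting. The model result is due to Austin, who showed that integrable couplings between nilpotent groups preserve the asymptotic cone~\cite{Aus16}.

Lamplighters are the natural test case in exponential growth. Delabie, Koivisto, Le Ma\^itre and Tessera showed that an orbit equivalence between $G$ and $H$ lifts to one between $F\wr G$ and $F\wr H$ with the same integrability~\cite[Corollary~7.3]{DKLMT22}. Correia and Dumoncel extended this to other halo products, and used isoperimetric profiles to show that many of the lifted couplings are optimal; see~\cite{CD26} and~\cite[Chapter~6]{Dum26}. Profiles cannot tell whether the implication can be reversed.

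\begin{question}\label{q:main}
If two lamplighters admit an integrable coupling, do their bases admit one?
\end{question}

The analogous question for quasi-isometries was answered by Genevois and Tessera for one-ended finitely presented bases~\cite{GT24b}, and then for bases with the thick bigon property~\cite{GT24a}. Lamplighters over $\Z$ had been classified by Eskin, Fisher and Whyte~\cite{EFW13}. The arguments of Genevois and Tessera rest on coarse homotopy, which integrable cocycles do not respect: even $\ld^{<\infty}$ orbit equivalence fails to preserve finite presentability~\cite[Corollary~8.2]{DKLMT22}. There are also measured rigidity theorems for wreath products which assume no integrability, such as~\cite{Sak09,CPS12}, but by~\cite{OW80} they necessarily concern non-amenable groups.

We answer Question~\ref{q:main} for all amenable bases. The terminology is recalled in Section~\ref{sec:prelim}.

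\begin{theoremletter}\label{thm:A}
Let $E,F$ be non-trivial finite groups, and let $G,H$ be infinite finitely generated amenable groups.
\begin{enumerate}[label=(\roman*)]
\item Let $1\le p\le\infty$. If $E\wr G$ and $F\wr H$ are $\ld^p$ measure equivalent, then $G$ and $H$ are $\ld^p$ measure equivalent.
\item Assume that $G$ is not virtually cyclic. Let $\varphi,\psi\colon\R_+\to\R_+$ be non-decreasing, with $\varphi(t)\ge t$. If there is a $(\varphi,\psi)$-integrable measure equivalence coupling from $E\wr G$ to $F\wr H$, then there is one from $G$ to $H$.
\end{enumerate}
\end{theoremletter}

The coupling of the bases is obtained from the given one, as follows.

\begin{theoremletter}\label{thm:B}
Let $E,F$ be non-trivial finite groups and let $G,H$ be finitely generated groups, with $G$ amenable and not virtually cyclic. Let $\Omega$ be an ergodic $(\ld^1,\ld^0)$ measure equivalence coupling from $E\wr G$ to $F\wr H$.
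\begin{enumerate}[label=(\roman*)]
\item The space $\Omega$ is a countable union of subsets which are measure equivalence couplings of the lamp subgroups $\bigoplus_GE$ and $\bigoplus_HF$.
\item There is a measure equivalence coupling $\Sigma$ from $G$ to $H$ whose cocycle at each $g\in G$ has the same distribution as the $H$-component of the cocycle of $\Omega$ at $g$, and likewise with $G$ and $H$ exchanged.
\item The index of $\Sigma$ is at least $\ln|E|/\ln|F|$, with equality if both cocycles of $\Omega$ are integrable.
\end{enumerate}
\end{theoremletter}

Item (iii) corresponds to the scaling condition of~\cite{GT24b}, where lamp groups of orders $a^r$ and $a^s$ force a quasi-$\frac sr$-to-one map between the bases.

\paragraph{Consequences.}
By Theorem~\ref{thm:A}, every invariant of integrable measure equivalence of the base is an invariant of the lamplighter. Austin's theorem thus gives:

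\begin{corollaryletter}\label{cor:C}
Let $G,H$ be infinite finitely generated nilpotent groups, and let $E_1,\dots,E_a$, $F_1,\dots,F_b$ be non-trivial finite groups. If
\[
E_1\wr(E_2\wr\dots(E_a\wr G))\quad\text{and}\quad F_1\wr(F_2\wr\dots(F_b\wr H))
\]
are $\ld^1$ measure equivalent, then $a=b$, and the Carnot groups associated with $G$ and $H$ are isomorphic.
\end{corollaryletter}

This yields exact integrability thresholds which isoperimetry does not detect. Both groups in the next statement have isoperimetric profile $\ln(n)^{1/4}$~\cite{Ers03}.

\begin{corollaryletter}\label{cor:D}
Let $F$ be a non-trivial finite group and let $p>0$. Then $F\wr\Z^4$ and $F\wr\mathrm{Heis}(\Z)$ are $\ld^p$ orbit equivalent if and only if $p<1$.
\end{corollaryletter}

\paragraph{Outline of the proof of Theorem~\ref{thm:B}.}
The cocycle is a random map $E\wr G\to F\wr H$. The point is to show that the position of the target lamplighter stays bounded in probability when the source lamps are changed at will. We express this as the existence of an invariant vector in a unitary representation.

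Suppose that there is no such vector, and resample the source lamps on a F\o lner set of size $q$. Doing so in two opposite orders produces two target paths with the same endpoints, and every target lamp which changes is visited by both. This leads to the conclusion that only $o(q)$ target lamps change. The information carried by the source lamps must then be stored in the target position, which has to move linearly in the number of resampled lamps. We exclude this with a random walk: it would give an $F\wr H$-invariant probability measure on very sparse lamp configurations.

The first step adapts the noise semigroup from the analysis of Boolean functions, and is in the spirit of Friedgut's junta theorem~\cite{Fri98}. The last step uses the limit configuration of Kaimanovich and Vershik~\cite{KV83}. The use of commutation between distant lamps comes from~\cite{GT24b}, and the use of unitary representations to study couplings of amenable groups comes from Shalom~\cite{Sha04}.

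\paragraph{Plan of the article.}
Section~\ref{sec:prelim} contains notation and elementary lemmas. Sections~\ref{sec:few} and~\ref{sec:many} prove the two estimates which together give an invariant vector. Theorem~\ref{thm:B} is proved in Section~\ref{sec:proof}, and the other statements in Section~\ref{sec:app}. Section~\ref{sec:questions} lists what is left open.

\section{Notations and preliminaries}\label{sec:prelim}

\subsection{Notations}

Write $\Gamma=E\wr G=M\rtimes G$ and $\Lambda=F\wr H=N\rtimes H$, where $M=\bigoplus_GE$ and $N=\bigoplus_HF$. Fix finite symmetric generating sets of $G$ and $H$, and generate $\Gamma$ and $\Lambda$ by adding the lamp group at the identity. Word lengths are denoted by $|\cdot|$, and balls around $1$ by $B_G(r)$ and $B_H(r)$. The degree of the Cayley graph of $H$ is $d$.

For a finite set $S\subset G$, we let $E^S\leqslant M$ be the subgroup of configurations supported in $S$, and $k_S$ a uniform random element of $E^S$. The \emph{size} of a path is its number of vertices, counted with multiplicity.

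\subsection{Couplings}

A \emph{measure equivalence coupling} from $\Gamma$ to $\Lambda$ is a standard $\sigma$-finite measure space $(\Omega,m)$ with commuting free measure-preserving actions of $\Lambda$ on the left and $\Gamma$ on the right, together with fundamental domains $X$ for $\Lambda$ and $Y$ for $\Gamma$ of finite positive measure. Its \emph{index} is $m(Y)/m(X)$. We normalise so that $m(X)=1$. The formula
\[
x\gamma=c(x,\gamma)\,(x\cdot\gamma),\qquad c(x,\gamma)\in\Lambda,\quad x\cdot\gamma\in X,
\]
defines a measure-preserving right action of $\Gamma$ on $X$ and a cocycle:
\[
c(x,\gamma\gamma')=c(x,\gamma)\,c(x\cdot\gamma,\gamma').
\]
The other cocycle is defined in the same way from $Y$.

Following~\cite{DKLMT22}, $c$ is \emph{$\varphi$-integrable} if for each $\gamma$ there is $\eps>0$ with $\int_X\varphi(\eps|c(x,\gamma)|)\,dx<\infty$. It is $\ld^p$ if this holds for $\varphi(t)=t^p$, and $\ld^\infty$ if each $|c(\cdot,\gamma)|$ is essentially bounded, while $\ld^0$ imposes nothing. The coupling is \emph{$(\varphi,\psi)$-integrable} if $c$ is $\varphi$-integrable and the other cocycle is $\psi$-integrable. It is $\ld^p$ if both cocycles are. Orbit equivalence is the case $X=Y$. The coupling is \emph{ergodic} if $\Lambda\times\Gamma$ acts ergodically on $\Omega$, or equivalently if $\Gamma$ acts ergodically on $X$. These definitions apply to any pair of finitely generated groups.

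\medskip
\emph{Until the end of Section~\ref{sec:proof}, we work under the hypotheses of Theorem~\ref{thm:B}.} In probabilistic statements, $x$ is a random point of $X$, independent of all the random group elements that we introduce. If $\gamma$ is a function of these elements, then $x\cdot\gamma$ has the same law as $x$ and is again independent of them. We use this repeatedly.

Since $G$ is not virtually cyclic, its growth is at least quadratic~\cite{WD84}.

\begin{lemma}\label{lem:H}
The group $H$ is amenable and not virtually cyclic.
\end{lemma}

\begin{proof}
A group which is measure equivalent to an infinite amenable group is infinite and amenable~\cite{Fur99}. As $c$ is integrable, the isoperimetric profiles satisfy $j_{1,\Lambda}\preccurlyeq j_{1,\Gamma}$ by~\cite[Theorem~1.1]{DKLMT22}. The F\o lner function of $G$ is at least quadratic~\cite{CSC93}, so $j_{1,\Gamma}(n)\preccurlyeq\sqrt{\ln n}$ by~\cite{Ers03}. If $H$ were virtually cyclic, we would have $j_{1,\Lambda}(n)\simeq\ln n$.
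\end{proof}

Write $c(x,\gamma)=(f(x,\gamma),h(x,\gamma))\in N\rtimes H$. The quotient $N\backslash\Omega$ is identified with $X\times H$, on which $\Gamma$ acts by
\[
(x,y)\gamma=(x\cdot\gamma,\;y\,h(x,\gamma)).
\]
We denote by $\pi$ the resulting unitary representation of $\Gamma$ on $\ld^2(X\times H)$.

\subsection{Traces}

Set $\ell(x)=1+\max_s|c(x,s)|$, where $s$ runs over the generators of $\Gamma$, and $L=\EE\,\ell(x)<\infty$. Fix a geodesic word for each element of $\Lambda$. Given a path $w=(\gamma_0,\dots,\gamma_n)$ in $\Gamma$, these words join the successive points $c(x,\gamma_i)$ into a path in $\Lambda$. The set of positions in $H$ visited by this path is the \emph{trace} $\Tr_x(w)$. The \emph{cost} of $w$ is $\sum_{i=0}^n\ell(x\cdot\gamma_i)$. The following facts are immediate.
\begin{enumerate}[label=(T\arabic*)]
\item The trace is connected and contains each $h(x,\gamma_i)$. The configurations $f(x,\gamma_0)$ and $f(x,\gamma_n)$ agree outside it.
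\item The edge $(\gamma_i,\gamma_{i+1})$ contributes at most $\ell(x\cdot\gamma_i)$ points to the trace, all within distance $\ell(x\cdot\gamma_i)$ of $h(x,\gamma_i)$. The cardinality and the diameter of the trace are at most the cost.
\item For a random path independent of $x$, the expected cost is $L$ times the expected size.
\item $\Tr_x(\gamma w)=h(x,\gamma)\Tr_{x\cdot\gamma}(w)$ for every $\gamma\in\Gamma$.
\end{enumerate}

We also set
\[
\Delta_x(\gamma,\gamma')=\{y\in H: f(x,\gamma)(y)\ne f(x,\gamma')(y)\},\qquad \|\gamma\|=\int_X|\Delta_x(1,\gamma)|\,dx.
\]
The cocycle identity gives $\Delta_x(\gamma,\gamma\gamma')=h(x,\gamma)\Delta_{x\cdot\gamma}(1,\gamma')$. Hence $\int_X|\Delta_x(\gamma,\gamma')|\,dx=\|\gamma^{-1}\gamma'\|$, and $\|\cdot\|$ is subadditive.

\subsection{Two counting lemmas}

\begin{lemma}\label{lem:lower}
For every $\eta>0$ there is $\kappa>0$ with the following property. Let $S\subset G$ be finite, and let $(\mathcal C_x)_{x\in X}$ be a measurable family of subsets of $\Lambda$, each with at most $T$ elements. If $\PP(c(x,k_S)\in\mathcal C_x)\ge\eta$, then $T\ge\kappa|E|^{|S|}$.
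\end{lemma}

\begin{proof}
Choose a finite set $K\subset\Gamma$ such that $X_0=X\cap YK$ has measure at least $1-\eta/2$. Fix $x\in X$ and $\lambda\in\Lambda$. If $x\cdot k\in X_0$ and $c(x,k)=\lambda$, then $\lambda^{-1}xk\in YK$. As $Y$ is a fundamental domain, this happens for at most $|K|$ elements $k$. Therefore $\eta/2\le|K|\,T\,|E|^{-|S|}$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $W\subset H$ be finite and let $t\ge1$. There are at most $\big(ed(|W|+t)/t\big)^t$ sets $C\subset H\setminus W$ with $|C|\le t$ all of whose connected components are adjacent to $W$.
\end{lemma}

\begin{proof}
Enumerate $H$. Explore $C$ by repeatedly testing the first untested vertex outside $W$ which is adjacent to $W$ or to a point of $C$ already found. The answers determine $C$. There are at most $d(|W|+t)$ of them, and at most $t$ are positive. Conclude with $\sum_{j\le t}\binom nj\le(en/t)^t$.
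\end{proof}

\subsection{Blocks in F\o lner sets}

Fix finite connected sets $Q_n\subset G$ containing $1$ such that $|Q_nK|/|Q_n|\to1$ for every non-empty finite $K\subset G$. They are obtained by translating suitable components of F\o lner sets. We write $q=|Q_n|$, and $o(\cdot)$ refers to $n\to\infty$. For each finite $K$, all but $o(q)$ points $g\in Q_n$ satisfy $gK\subset Q_n$. Finally, set $\beta(r)=r/|B_G(r)|$, which tends to $0$.

\begin{lemma}\label{lem:blocks}
Let $r\ge1$ be an integer. For $n$ large, there are points $p_1,\dots,p_J\in Q_n$, with $J\le2\beta(r)q$, and disjoint connected sets $V_i$, with $p_i\in V_i\subset p_iB_G(2r)$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\bigcup_iV_i$ contains $Q_n$ and has at most $2q$ elements;
\item some closed path based at $1$, of size at most $20\beta(r)q$, visits $p_1,\dots,p_J$ in this order.
\end{enumerate}
\end{lemma}

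\begin{proof}
Take $n$ such that $|Q_nB_G(2r)|\le2q$. Let $P\ni1$ be a maximal subset of $Q_n$ with mutual distances greater than $2r$, and let $J=|P|$. Then $J|B_G(r)|\le2q$. Assign each point of $PB_G(2r)\supset Q_n$ to a nearest point of $P$, breaking ties by a fixed order. The resulting cells are connected. Since $Q_n$ is connected, joining the points of $P$ at distance at most $4r+1$ gives a connected graph. Going around a spanning tree of this graph gives a closed path of size at most $10rJ$. Number $P$ in order of first visit.
\end{proof}

\section{Without invariant vectors, few lamps change}\label{sec:few}

\begin{proposition}\label{prop:few}
If $\pi$ has no non-zero $M$-invariant vector, then $\max_{k\in E^{Q_n}}\|k\|=o(q)$.
\end{proposition}

\begin{proof}
Fix an integer $u\ge1$, and then $r$ such that $22\beta(r)\le2^{-u}/u$. For $n$ large, take the blocks $V_i$ given by Lemma~\ref{lem:blocks}.

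For $t>0$, declare each index $i$ \emph{active} with probability $1-2^{-t}\le t$. Let $k_i$ be uniform in $E^{V_i}$ if $i$ is active and trivial otherwise, all choices being independent. The $k_i$ commute. The law $\nu_t$ of $k=k_1\cdots k_J$ is symmetric, and $\nu_t*\nu_{t'}=\nu_{t+t'}$. Set $\Psi(t)=\EE\|k\|$. We write $k_{<i}$ and $k_{>i}$ for the partial products.

Going around a spanning tree of $V_i$ gives a path $e_i$ from $p_i$ to $k_ip_i$, of size at most $3|V_i|$, which depends only on $k_i$. We define two paths from $1$ to $k$. The first follows the closed path of Lemma~\ref{lem:blocks} and makes the excursion $k_{<i}e_i$ at $p_i$ whenever $i$ is active. The second follows the closed path backwards and makes the excursions $k_{>i}e_i$. Put
\[
A_i^+=\Tr_x(k_{<i}e_i),\qquad A_i^-=\Tr_x(k_{>i}e_i)
\]
if $i$ is active, and $A_i^\pm=\emptyset$ otherwise. By (T2) and (T3),
\begin{equation}\label{eq:exc}
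\EE\sum_i|A_i^\pm|\le6Ltq.
\end{equation}
The rest of each path consists of $J+1$ pieces of total size at most $22\beta(r)q$. For $t\ge2^{-u}$, their traces have expected total cardinality at most $Ltq/u$. By (T1), the set $\Delta=\Delta_x(1,k)$ lies in the traces of both paths. Hence, for such $t$, we have $\Psi(t)\le7Ltq$ and
\begin{equation}\label{eq:both}
\Psi(t)\le\frac{2Ltq}{u}+\EE\Big|\Delta\cap\bigcup_{i,j}(A_i^+\cap A_j^-)\Big|.
\end{equation}

We first choose $t$. Let $\rho_x(y)=\PP(y\in\Delta\mid x)$.

\begin{claim}\label{cl:overlap}
For some $t\in\{2^{-1},\dots,2^{-u}\}$, one has $\EE\sum_y\rho_x(y)^2\le14Ltq/u$.
\end{claim}

Let $k,k'$ be independent with law $\nu_t$. Then $\Delta_x(k,k')\subset\Delta_x(1,k)\cup\Delta_x(1,k')$, and $k^{-1}k'$ has law $\nu_{2t}$. Inclusion--exclusion gives $\Psi(2t)\le2\Psi(t)-\EE\sum_y\rho_x(y)^2$, that is,
\[
\frac1{2t}\,\EE\sum_y\rho_x(y)^2\le\frac{\Psi(t)}t-\frac{\Psi(2t)}{2t}.
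\]
The sum of the right-hand sides over the $u$ values of $t$ telescopes, and is at most $7Lq$. This proves the claim. We fix such a $t$, and treat the terms $i\ne j$ and $i=j$ of~\eqref{eq:both} separately.

\begin{claim}\label{cl:off}
One has $\EE\big|\Delta\cap\bigcup_{i\ne j}(A_i^+\cap A_j^-)\big|\le32u^{-1/3}Ltq$.
\end{claim}

Put $\eta=u^{-1/3}$ and $a_x^\pm(y)=\PP(y\in\bigcup_iA_i^\pm\mid x)$, and let $U_x=\{y:a_x^-(y)>\eta\}$. By~\eqref{eq:exc}, $\EE|U_x|\le6Ltq/\eta$. The Cauchy--Schwarz inequality and Claim~\ref{cl:overlap} give
\[
\EE|\Delta\cap U_x|=\EE\sum_{y\in U_x}\rho_x(y)\le\Big(\frac{6Ltq}\eta\cdot\frac{14Ltq}u\Big)^{1/2}\le10\eta Ltq.
\]
Now fix $x$ and $y\notin U_x$. The set $A_i^+$ depends only on the choices made at indices $\le i$, and $A_j^-$ only on those made at indices $\ge j$. Conditioning on the least $i$ such that $y\in A_i^+$, we obtain
\[
\PP\big(y\in A_i^+\cap A_j^-\text{ for some }i<j\mid x\big)\le a_x^+(y)\,a_x^-(y)\le\eta\,a_x^+(y).
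\]
Summing over $y$ and using~\eqref{eq:exc}, we see that the pairs $i<j$ contribute at most $16\eta Ltq$ in all.

For the pairs $i>j$, we look from the other endpoint. The point $x'=x\cdot k$ has the law of $x$ and is independent of all the choices. By (T4), once $x'$ is given, $h(x,k)^{-1}A_i^+$ depends only on the indices $\ge i$, and $h(x,k)^{-1}A_j^-$ only on the indices $\le j$. Moreover $h(x,k)^{-1}\Delta=\Delta_{x'}(1,k^{-1})$, and $k^{-1}$ has law $\nu_t$. The previous argument thus applies with the two signs exchanged, and the claim follows.

\begin{claim}\label{cl:diag}
One has $\sum_i\EE|A_i^+\cap A_i^-|=o(q)$.
\end{claim}

The excursions $k_{<i}e_i$ and $k_{>i}e_i$ have size at most $3|B_G(2r)|$. Their costs are therefore uniformly integrable, as $n$ and $i$ vary. Their traces start at two points at distance $|h(x_i,b_i)|$, where
\[
x_i=x\cdot(k_{<i}p_i),\qquad b_i=p_i^{-1}k_{<i}^{-1}k_{>i}\,p_i.
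\]
So there is a function $\eps(R)$, tending to $0$ and independent of $n$ and $i$, such that
\begin{equation}\label{eq:diag}
\EE|A_i^+\cap A_i^-|\le\eps(R)+R\,\PP\big(|h(x_i,b_i)|\le2R\big)\qquad\text{for all }R\ge1.
\end{equation}

For a finite set $V\subset G$, let $P_V$ be the orthogonal projection onto the $E^V$-invariant vectors of $\pi$. Let $\mathbf v$ be the indicator function of $X\times\{1\}$. Since $x_i$ has the law of $x$ and is independent of $b_i$,
\[
\PP\big(|h(x_i,b_i)|\le2R\big)=\langle T_i\mathbf 1_{X\times B_H(2R)},\mathbf v\rangle\le|B_H(2R)|^{1/2}\,\|T_i\mathbf v\|_2,
\]
where $T_i$ is the self-adjoint operator
\[
T_i=\EE\,\pi(b_i)=\prod_{j\ne i}\big(2^{-t}+(1-2^{-t})P_{p_i^{-1}V_j}\big).
\]
The projections $P_{\{g\}}$ commute, and $P_V=\prod_{g\in V}P_{\{g\}}$. Their joint spectral measure at $\mathbf v$ is the law of a random subset $\chi\subset G$, where $P_V$ corresponds to the indicator of the event $\chi\cap V=\emptyset$.

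The set $\chi$ is almost surely infinite. Otherwise, some non-zero vector would be fixed by all the lamps outside a finite set $K$. The sum of the $E^K$-translates of its absolute value would be a non-zero $M$-invariant vector, against our assumption.

If $p_iB_G(R')\subset Q_n$, then $\chi$ meets at least $|\chi\cap B_G(R')|/|B_G(2r)|-1$ of the sets $p_i^{-1}V_j$ with $j\ne i$. Now
\[
\|T_i\mathbf v\|_2^2=\EE\,4^{-t\,\#\{j\ne i\,:\,\chi\cap p_i^{-1}V_j\ne\emptyset\}}
\]
and $t\ge2^{-u}$. Thus $\|T_i\mathbf v\|_2\to0$ as $R'\to\infty$, uniformly over such $n$ and $i$. For each $R'$ there are only $o(q)$ other indices, and $J\le q$. Summing~\eqref{eq:diag} over $i$, and letting $n$, then $R'$, then $R$ tend to infinity, proves the claim.

\medskip
Inserting the last two claims into~\eqref{eq:both} and using subadditivity, we get
\[
\Psi(1)\le\Psi(t)/t\le34u^{-1/3}Lq+o(q).
\]
Splitting the blocks into two classes by fair coin tosses writes a uniform element of $\prod_iE^{V_i}$ as a product of two elements of law $\nu_1$. Any fixed element of this group is a product of two uniform elements. Hence $\|k\|\le4\Psi(1)$ for every $k\in E^{Q_n}$. As $u$ was arbitrary, the proposition follows.
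\end{proof}

\section{Many lamps must change}\label{sec:many}

\subsection{Lamps move the position slowly}

\begin{proposition}\label{prop:slow}
For every $\eps>0$, there are arbitrarily large finite sets $S\subset G$ such that $\EE|h(x,k_S)|\le\eps|S|$.
\end{proposition}

We will use a symmetric probability measure $\mu$ on $G$ whose support generates $G$, whose first moment $\bar\mu$ is finite, and whose random walk is transient. By Varopoulos' theorem~\cite[Theorem~3.24]{Woe00}, the step law $\varsigma$ of the simple random walk will do, unless $G$ is virtually $\Z^2$. In that case take $\mu=\sum_{n\ge1}a_n\varsigma^{*n}$, where $1-(1-z)^{3/4}=\sum a_nz^n$. The first moment is finite because $a_n=O(n^{-7/4})$ and $\varsigma^{*n}$ has first moment $O(\sqrt n)$. The walk is transient because the coefficients of $(1-z)^{-3/4}$ are $O(n^{-1/4})$ and $\varsigma^{*n}(1)=O(1/n)$.

Let $\delta>0$ be the probability that the $\mu$-walk never returns to $1$. Its Green function $\mathcal G(g)=\sum_n\mu^{*n}(g)$ tends to $0$ at infinity, since $\mu^{*n}(g)\le\mu^{*2\lfloor n/2\rfloor}(1)$.

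\begin{proof}[Proof of Proposition~\ref{prop:slow}]
Suppose that $\EE|h(x,k_S)|\ge\eps|S|$ for all finite sets $S$ of large enough cardinality.

\medskip\noindent\emph{Step 1: a fast random walk.}
Choose a finite set $S\ni1$ so large that the above inequality applies to all finite sets containing it, and that $\eps\delta|S|/2\ge1001L\bar\mu$. By taking its points far apart, we also arrange that $\sum_{s'\in S\setminus\{s\}}\mathcal G(ss'^{-1})\le\delta/2$ for each $s\in S$.

Let $(g_i)_{i\in\Z}$ be a two-sided $\mu$-walk with $g_0=1$. For each $i$ and each $s\in S$, with probability at least $\delta/2$ the point $g_is$ lies in no $g_jS$ with $j>i$. Therefore
\begin{equation}\label{eq:range}
\EE\,|\{g_0,\dots,g_n\}S|\ge n\delta|S|/2.
\end{equation}
Given $(g_i)$, choose independent uniform elements $k_i\in E^{\{g_i,g_{i+1}\}S}$, and set $k_{i,j}=k_ik_{i+1}\cdots k_{j-1}$ for $i\le j$. The elements $g_i^{-1}k_ig_{i+1}$ are independent with a common law $\nu$. This law has finite first moment, and its support generates $\Gamma$. For each $i$, both sequences
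\begin{equation}\label{eq:walks}
(k_{i,i+t}\,g_{i+t})_{t\ge0}\qquad\text{and}\qquad(k_{i-t,i}\,g_{i-t})_{t\ge0}
\end{equation}
have the law of the $\nu$-walk after left multiplication by $g_i^{-1}$. For the second one, this holds because $\mu$ is symmetric, and because multiplying by $k_j$ on either side replaces the lamps over $\{g_j,g_{j+1}\}S$ by fresh uniform values.

Let $(W_t)$ be a $\nu$-walk from $1$. As $\Gamma$ is ergodic on $X$, the skew product of $X$ with the shift on the increments is ergodic~\cite{Kak51}. By Kingman's theorem, $|h(x,W_t)|/t$ converges to a constant $v$, almost surely and in $\ld^1$.

Call \emph{flat} a path which keeps the lamps fixed and joins successive points $g_i$ by geodesics. A flat path covering $n$ steps has expected cost $L(\bar\mu n+1)$. Given $(g_i)$, the element $k_{0,n}$ is uniform in $E^{\{g_0,\dots,g_n\}S}$, and it is joined to $k_{0,n}g_n$ by such a path. Our assumption and~\eqref{eq:range} thus give
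\[
v\ge\eps\delta|S|/2-L\bar\mu\ge1000L\bar\mu.
\]

Realise each increment of $(W_t)$ by a fixed geodesic word. The costs of the steps form a stationary integrable sequence. So almost surely the $t$-th cost is $o(t)$, and the first $t$ costs have sum $O(t)$. Consequently,
\begin{equation}\label{eq:escape}
\text{the trace of the $t$-th step lies at distance $vt+o(t)$ from $1$.}
\end{equation}
By (T1), $f(x,W_t)$ converges pointwise to a configuration $\xi\in F^H$. It is \emph{thin}, meaning that $|\supp\xi\cap B_H(R)|=O(R)$. Let $\eta_x$ be its law given $x$.

\medskip\noindent\emph{Step 2: the measure $\eta_x$ has an atom with positive probability.}
Let $\xi^+$ and $\xi^-$ be the limit configurations of the two walks~\eqref{eq:walks} with $i=0$. Given $x$, they are independent with law $\eta_x$. Join $k_{-n,0}g_{-n}$ to $k_{0,n}g_n$ by the following five legs:
\begin{enumerate}[label=(\arabic*)]
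\item a flat path from $k_{-n,0}g_{-n}$ to $k_{-n,0}$;
\item the points $k_{-n,j}g_j$, for $j=0,\dots,n$;
\item a flat path from $k_{-n,n}g_n$ to $k_{-n,n}g_{-n}$;
\item the points $k_{j,n}g_j$, for $j=-n,\dots,0$;
\item a flat path from $k_{0,n}$ to $k_{0,n}g_n$.
\end{enumerate}
Leg (2) is the part between times $n$ and $2n$ of a walk~\eqref{eq:walks} started at $g_{-n}$. Leg (4), read backwards, is the same part of a walk started at $g_n$. The points $x\cdot g_{\pm n}$ have the law of $x$ and are independent of the walks. By~\eqref{eq:escape} and (T4), with probability tending to $1$, the traces of these two legs are at distance at least $0.9vn$ from $h(x,g_{-n})$ and from $h(x,g_n)$ respectively.

Legs (1), (3), (5) and the flat path from $g_{-n}$ to $g_n$ have expected total cost $L(6\bar\mu n+4)$. For $n$ large, this total cost is at most $vn/4$ with probability at least $3/4$.

Suppose that both events occur. Then $|h(x,g_{\pm n})|\le vn/4$, so the traces of legs (2) and (4) are at distance at least $0.65vn$ from $1$. Each flat leg shares an endpoint with one of them, so its trace is at distance at least $0.4vn$ from $1$. By (T1), $f(x,k_{-n,0}g_{-n})$ and $f(x,k_{0,n}g_n)$ agree on $B_H(vn/4)$.

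This happens with probability at least $1/2$ for every large $n$, whence $\PP(\xi^+=\xi^-)\ge1/2$. This proves Step~2.

\medskip\noindent\emph{Step 3: an invariant measure on thin configurations.}
The group $\Lambda$ acts on $F^H$, with $N$ acting by left multiplication and $H$ by translation. This action preserves thinness, and
\[
\eta_x=\sum_\gamma\nu(\gamma)\,c(x,\gamma)_*\eta_{x\cdot\gamma}.
\]
Let $\alpha(x)=\max_\xi\eta_x(\{\xi\})$. Then $\alpha(x)\le\sum_\gamma\nu(\gamma)\alpha(x\cdot\gamma)$, and both sides have the same integral, so they are equal. By strict convexity of $\ld^2(X)$, the function $\alpha$ is $\Gamma$-invariant. It is thus constant, and it is positive by Step~2.

Let $\mathcal A_x$ be the non-empty finite set of atoms of mass $\alpha$. The displayed identity forces $\mathcal A_x\subset c(x,\gamma)\mathcal A_{x\cdot\gamma}$ for $\gamma\in\supp\nu$. The two sides have the same finite expected cardinality, so they are equal. Equality then extends to all $\gamma\in\Gamma$.

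Send $\lambda x\in\Omega$ to the uniform measure on $\lambda\mathcal A_x$. This map is $\Gamma$-invariant and $\Lambda$-equivariant. Its average over $Y\cong\Omega/\Gamma$ is a $\Lambda$-invariant probability measure on $F^H$, carried by thin configurations. But the only $N$-invariant probability measure on $F^H$ is the uniform product measure. For that measure, almost surely
\[
|\supp\xi\cap B_H(R)|\sim(1-1/|F|)\,|B_H(R)|.
\]
This is not $O(R)$, since $H$ is not virtually cyclic (Lemma~\ref{lem:H}). We have reached a contradiction.
\end{proof}

\subsection{Counting the values of the cocycle}

\begin{proposition}\label{prop:invariant}
The representation $\pi$ has a non-zero $M$-invariant vector.
\end{proposition}

\begin{proof}
Suppose not, and fix $\eps>0$. Choose $r$ with $20\beta(r)\le\eps$. By Proposition~\ref{prop:slow}, there is a finite set $S$ with $|S|\ge r/\eps$ and $\EE|h(x,k_S)|\le\eps|S|$. Let $n$ be large, and put $I=\lceil q/|S|\rceil$, so that $I\le2q/|S|\le2\eps q/r$.

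Pick $g_1,\dots,g_I$ independently and uniformly in $\{g\in Q_n:gS\subset Q_n\}$. All but $o(q)$ points of $Q_n$ belong to $U=\bigcup_ig_iS$ with probability at least $1-1/e$. We may therefore fix a choice such that $|U|\ge q/2$. Adding detours of length at most $4r$ to the path of Lemma~\ref{lem:blocks} gives a closed path of size at most $9\eps q$ through all the $g_i$. We renumber them in order of visit.

Let $k_1,\dots,k_I$ be independent copies of $k_S$. Then $k=\prod_ig_ik_ig_i^{-1}$ is uniform in $E^U$. We reach $k$ by following the closed path and making at $g_i$ an excursion which spells $k_i$. The size of this excursion is bounded in terms of $S$. So there is $R$, independent of $n$, such that the cost $\omega$ of each excursion satisfies $\EE[\omega\mathbf 1_{\omega>R}]\le1$. Let $C\subset H$ be the union of:
\begin{itemize}
\item the traces of the $I+1$ pieces of the path lying outside the excursions;
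\item for each excursion, a geodesic of $H$ between its initial and final target positions;
\item the traces of the excursions of cost greater than $R$.
\end{itemize}
Then
\[
\EE|C|\le L(9\eps q+I)+I\eps|S|+I\le15L\eps q.
\]
The set $C$ is connected and contains $1$ and $h(x,k)$. By (T1) and (T2), $\supp f(x,k)\subset CB_H(R)$.

Put $t=60L\eps q$. By Proposition~\ref{prop:few} and Markov's inequality, there is a sequence $\delta_n\to0$ such that, with probability at least $1/2$,
\[
|C|\le t\qquad\text{and}\qquad|\supp f(x,k)|\le\delta_nq.
\]
On this event there are at most $(2ed)^t$ possibilities for $C$, by Lemma~\ref{lem:upper} with $W=\{1\}$. Given $C$, there are at most $t$ possibilities for $h(x,k)$. There are $e^{o(q)}$ possibilities for $f(x,k)$, as it has $o(q)$ non-trivial values in a prescribed set of $O(q)$ sites. Lemma~\ref{lem:lower} gives, as $n\to\infty$,
\[
\tfrac12\ln|E|\le60L\eps\ln(2ed).
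\]
This is false when $\eps$ is small.
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:proof}

Consider the two quotients
\[
\Omega_1=N\backslash\Omega\cong X\times H,\qquad\Omega_2=\Omega/M\cong Y\times G,
\]
with their natural measures $m_1$ and $m_2$. Through the inclusions $H\leqslant\Lambda$ and $G\leqslant\Gamma$, both carry commuting measure-preserving actions of $H$ and $G$.

Let $Z$ be a standard Borel space realising the $\sigma$-algebra of $(N\times M)$-invariant subsets of $\Omega$, modulo null sets. It carries an ergodic non-singular action of $H\times G$, and there are equivariant maps $\Omega_i\to Z$. We identify subsets of $Z$ with their preimages. The images $\bar m_1,\bar m_2$ of $m_1,m_2$ are invariant measures on $Z$ with the same null sets. We have to show that they are $\sigma$-finite.

By Proposition~\ref{prop:invariant}, a superlevel set of the absolute value of an invariant vector is a subset of $Z$ of finite positive $\bar m_1$-measure. Its translates cover $Z$ by ergodicity. Hence $\bar m_1$ is $\sigma$-finite.

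\begin{lemma}\label{lem:index}
Let $\theta\ge0$. Assume that, for every $D\subset Z$ with $\bar m_1(D)<\infty$, there is a measurable function $u\colon Z\to\R_+$ such that $\int u\,d\bar m_1\le\theta$ and $\sum_{g\in G}u(zg)\ge1$ for almost every $z\in D$. Then $\ln|E|\le\theta\ln|F|$.
\end{lemma}

\begin{proof}
We first show that, for every such $D$,
\begin{equation}\label{eq:density}
\limsup_{n\to\infty}\frac{\bar m_1(DQ_n^{-1})}{q}\le\theta.
\end{equation}
Given $0<\eps<1$, choose a finite set $K\subset G$ such that $D'=\{z\in D:\sum_{g\in K}u(zg)\ge1-\eps\}$ satisfies $\bar m_1(D\setminus D')\le\eps$. For $z\in D'Q_n^{-1}$ we have $\sum_{g\in Q_nK}u(zg)\ge1-\eps$. Thus
\[
\bar m_1(DQ_n^{-1})\le\eps q+\theta|Q_nK|/(1-\eps),
\]
and~\eqref{eq:density} follows.

Now fix $\theta'>\theta$, put $\eta=(1-\theta/\theta')/3$, and let $\eps>0$. Given $D$, call $x\in X$ \emph{good} if $\{x\}\times B_H(\ell(x))\subset D$. As $\bar m_1$ is $\sigma$-finite, we can choose $D$ of finite measure such that the integral of $\ell$ over the points which are not good is at most $\eps$. Set
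\[
W_x=\{1\}\cup\{y\in H:(x,y^{-1})\in DQ_n^{-1}\}.
\]
Then $\EE|W_x|\le1+\bar m_1(DQ_n^{-1})$. By~\eqref{eq:density} and Markov's inequality, $\PP(|W_x|\le\theta'q)\ge2\eta$ for $n$ large.

Let $k=k_{Q_n}$. Going around a spanning tree of $Q_n$ gives a path $w$ from $1$ to $k$, of size at most $3q$, whose vertices have the form $\gamma=ag$ with $a\in M$ and $g\in Q_n$. Suppose that $x\cdot\gamma$ is good, and that $y$ is within distance $\ell(x\cdot\gamma)$ of $h(x,\gamma)$. Then
\[
(x,y^{-1})\,ag=(x\cdot\gamma,\;y^{-1}h(x,\gamma))\in D.
\]
Since $Dg^{-1}$ is $M$-invariant, it follows that $y\in W_x$. By (T2), the set $C=\Tr_x(w)\setminus W_x$ therefore satisfies $\EE|C|\le3\eps q$.

Put $\tau=3\eps/\eta$. With probability at least $\eta$, we have both $|W_x|\le\theta'q$ and $|C|\le\tau q$. Every component of $C$ is adjacent to $W_x$, because the trace is connected and contains $1$. Moreover $W_x\cup C$ contains $h(x,k)$ and $\supp f(x,k)$. By Lemma~\ref{lem:upper}, on this event $c(x,k)$ lies in a set which depends only on $x$ and has at most
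\[
\Big(\frac{ed(\theta'+\tau)}\tau\Big)^{\tau q}\,(\theta'+\tau)q\,|F|^{(\theta'+\tau)q}
\]
elements. Lemma~\ref{lem:lower} gives, as $n\to\infty$,
\[
\ln|E|\le\tau\ln\frac{ed(\theta'+\tau)}\tau+(\theta'+\tau)\ln|F|.
\]
Let $\eps\to0$, and then $\theta'\to\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
\emph{(i)} Suppose that, for every $D$ of finite $\bar m_1$-measure, almost every $z\in D$ satisfies $zg\in D$ for infinitely many $g\in G$. Taking for $u$ a small multiple of $\mathbf 1_D$, we could apply Lemma~\ref{lem:index} with any $\theta>0$. This is impossible, as $E$ is non-trivial.

So there are an integer $j$ and a set $D_0\subset Z$ of positive measure such that $\#\{g:zg\in D_0\}\le j$ for all $z\in D_0$. The same bound then holds for all $z\in Z$. Since $\Omega_2\cong Y\times G$, we get $\bar m_2(D_0)\le j\,m(Y)$. By ergodicity, $\bar m_2$ is $\sigma$-finite.

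The derivative $d\bar m_2/d\bar m_1$ is invariant, hence constant. Rescale $m_2$ so that $\bar m_1=\bar m_2=:\bar m$. The preimage in $\Omega$ of a set of finite positive $\bar m$-measure is $(N\times M)$-invariant, and has finite measure both modulo $N$ and modulo $M$. This proves (i).

\medskip\noindent\emph{(ii)} Disintegrate $m_i=\int_Zm_{i,z}\,d\bar m(z)$ into probability measures, and form the fibre product
\[
\Sigma=\Omega_1\times_Z\Omega_2,\qquad\text{with the measure }\int_Zm_{1,z}\otimes m_{2,z}\,d\bar m(z).
\]
By uniqueness of disintegration, the diagonal actions of $H$ and $G$ preserve this measure. Both projections $\Sigma\to\Omega_i$ are equivariant and measure-preserving.

The preimage $X'$ of $X\subset\Omega_1$ is thus a fundamental domain for $H$, of measure $1$. Likewise, the preimage $Y'$ of $Y\subset\Omega_2$ is a fundamental domain for $G$, of measure $\theta=m_2(Y)<\infty$. So $\Sigma$ is a coupling from $G$ to $H$ of index $\theta$. If $\sigma\in X'$ lies over $x\in X$, then $\sigma g\in h(x,g)X'$. The cocycle of $\Sigma$ at $g$ is therefore the pull-back of $h(\cdot,g)$. The same argument applies to $Y'$.

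\medskip\noindent\emph{(iii)} Let $u(z)=m_{2,z}(Y)$. Then $\int u\,d\bar m=\theta$, and almost everywhere
\[
\sum_{g\in G}u(zg)=\sum_{g\in G}m_{2,z}(Yg^{-1})=1.
\]
Lemma~\ref{lem:index} gives $\ln|E|\le\theta\ln|F|$. If the other cocycle is integrable too, then Lemma~\ref{lem:H} allows us to exchange the two lamplighters. The construction yields the same $\Sigma$, up to a scaling of the measure, now viewed as a coupling from $H$ to $G$ of index $1/\theta$. Hence $\ln|F|\le\theta^{-1}\ln|E|$, and equality holds.
\end{proof}

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Almost every ergodic component of a coupling is a coupling~\cite[Lemma~2.2]{Fur99}. As integrability consists of countably many conditions, almost every component inherits it. So we may assume that the coupling is ergodic.

If $G$ is not virtually cyclic, we apply Theorem~\ref{thm:B}(ii). The projection of a lamplighter onto its base does not increase word length, so each cocycle of $\Sigma$ satisfies the integrability condition of the corresponding cocycle of $\Omega$. This proves (ii). It also proves (i) when $G$, or by symmetry $H$, is not virtually cyclic. In the remaining case, $G$ and $H$ are commensurable, hence $\ld^\infty$ measure equivalent.
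\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Say $a\le b$. Applying Theorem~\ref{thm:A}(i) $a$ times, we find that $G$ is $\ld^1$ measure equivalent to a $(b-a)$-fold iterated lamplighter over $H$. By Bowen's theorem~\cite[Theorem~B.2]{Aus16}, these two groups have the same growth, which forces $a=b$. By Austin's theorem~\cite{Aus16}, the asymptotic cones of $G$ and $H$ are then biLipschitz equivalent. They are isomorphic Carnot groups by Pansu's theorem~\cite{Pan89}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
The groups $\Z^4$ and $\mathrm{Heis}(\Z)$ are $\ld^p$ orbit equivalent for every $p<1$ by~\cite[Section~6]{DKLMT22}, and this lifts to the lamplighters by~\cite[Corollary~7.3]{DKLMT22}. An $\ld^p$ orbit equivalence with $p\ge1$ would be an $\ld^1$ measure equivalence. Corollary~\ref{cor:C} excludes it, since $\R^4$ is not isomorphic to the real Heisenberg group.
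\end{proof}

\section{Comments and questions}\label{sec:questions}

The lifting theorem of~\cite{DKLMT22} starts from an orbit equivalence of the bases. For $E=F$ and two integrable cocycles, Theorem~\ref{thm:B} returns a measure equivalence of index $1$. We do not know whether it can be turned into an orbit equivalence without losing integrability, so the two results do not yet combine into an equivalence.

\begin{question}
Let $p\ge1$ and let $G,H$ be amenable. If $F\wr G$ and $F\wr H$ are $\ld^p$ orbit equivalent, are $G$ and $H$ $\ld^p$ orbit equivalent?
\end{question}

All our estimates rely on (T3), and thus on a finite first moment.

\begin{question}
Does Theorem~\ref{thm:A}(i) hold for some $0<p<1$?
\end{question}

Finally, the proof of Proposition~\ref{prop:invariant} uses that a site carries a bounded amount of information. This fails for the lampshufflers and lampcloners studied in~\cite{CD26,Dum26}.

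\begin{question}
Is the base of an amenable lampshuffler, or of an amenable lampcloner, an invariant of $\ld^1$ measure equivalence?
\end{question}

\begin{thebibliography}{DKLMT22}

\bibitem[Aus16]{Aus16} T.~Austin, \emph{Integrable measure equivalence for groups of polynomial growth}, with an appendix by L.~Bowen, Groups Geom. Dyn. 10 (2016), 117--154.

\bibitem[CD26]{CD26} C.~Correia and V.~Dumoncel, \emph{On quantitative orbit equivalence for lamplighter-like groups}, arXiv:2604.14945.

\bibitem[CPS12]{CPS12} I.~Chifan, S.~Popa and J.~O.~Sizemore, \emph{Some OE and W$^*$-rigidity results for actions by wreath product groups}, J. Funct. Anal. 263 (2012), 3422--3448.

\bibitem[CSC93]{CSC93} T.~Coulhon and L.~Saloff-Coste, \emph{Isop\'erim\'etrie pour les groupes et les vari\'et\'es}, Rev. Mat. Iberoam. 9 (1993), 293--314.

\bibitem[DKLMT22]{DKLMT22} T.~Delabie, J.~Koivisto, F.~Le Ma\^itre and R.~Tessera, \emph{Quantitative measure equivalence between amenable groups}, Ann. H. Lebesgue 5 (2022), 1417--1487.

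\bibitem[Dum26]{Dum26} V.~Dumoncel, \emph{Analytic, geometric and measured aspects of lamplighter-like groups}, PhD thesis, Universit\'e Paris Cit\'e, 2026, arXiv:2609.33756.

\bibitem[EFW13]{EFW13} A.~Eskin, D.~Fisher and K.~Whyte, \emph{Coarse differentiation of quasi-isometries II: Rigidity for Sol and lamplighter groups}, Ann. of Math. 177 (2013), 869--910.

\bibitem[Ers03]{Ers03} A.~Erschler, \emph{On isoperimetric profiles of finitely generated groups}, Geom. Dedicata 100 (2003), 157--171.

\bibitem[Fri98]{Fri98} E.~Friedgut, \emph{Boolean functions with low average sensitivity depend on few coordinates}, Combinatorica 18 (1998), 27--35.

\bibitem[Fur99]{Fur99} A.~Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. 150 (1999), 1059--1081.

\bibitem[GT24a]{GT24a} A.~Genevois and R.~Tessera, \emph{Lamplighter-like geometry of groups}, arXiv:2401.13520.

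\bibitem[GT24b]{GT24b} A.~Genevois and R.~Tessera, \emph{Asymptotic geometry of lamplighters over one-ended groups}, Invent. Math. 238 (2024), 1--67.

\bibitem[Kak51]{Kak51} S.~Kakutani, \emph{Random ergodic theorems and Markoff processes with a stable distribution}, Proc. Second Berkeley Symposium on Mathematical Statistics and Probability (1951), 247--261.

\bibitem[KV83]{KV83} V.~Kaimanovich and A.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.

\bibitem[OW80]{OW80} D.~Ornstein and B.~Weiss, \emph{Ergodic theory of amenable group actions I: The Rohlin lemma}, Bull. Amer. Math. Soc. 2 (1980), 161--164.

\bibitem[Pan89]{Pan89} P.~Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989), 1--60.

\bibitem[Sak09]{Sak09} H.~Sako, \emph{Measure equivalence rigidity and bi-exactness of groups}, J. Funct. Anal. 257 (2009), 3167--3202.

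\bibitem[Sha04]{Sha04} Y.~Shalom, \emph{Harmonic analysis, cohomology, and the large-scale geometry of amenable groups}, Acta Math. 192 (2004), 119--185.

\bibitem[WD84]{WD84} A.~J.~Wilkie and L.~van den Dries, \emph{An effective bound for groups of linear growth}, Arch. Math. 42 (1984), 391--396.

\bibitem[Woe00]{Woe00} W.~Woess, \emph{Random walks on infinite graphs and groups}, Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
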